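\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P^2}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\dbar}{\overline\partial}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\title{Complements of pseudoholomorphic curves\\ in the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

Abstract. We prove that the complement of a nodal symplectic curve in the
complex projective plane has abelian fundamental group. We also prove that
the complement of a symplectic curve with arbitrary complex singularities
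is an almost complex Stein manifold.

\section{Introduction}

Gromov \cite{Gr} showed that the lines and conics of the complex projective
plane $\PP$ persist when its complex structure is replaced by any almost
complex structure $J$ tamed by the Fubini--Study form $\omega$. The
symplectic isotopy problem asks whether every smooth, or more generally
nodal, $J$-holomorphic curve is isotopic to an algebraic one. For smooth
curves this was proved in degree 3 by Sikorav \cite{Sik}, up to degree 6 by
Shevchishin \cite{Sh1}, and up to degree 17 by Siebert and Tian \cite{SiT}.
For irreducible nodal curves it was proved in genus 0 by Barraud \cite{Ba}
and up to genus 4 by Shevchishin \cite{Sh2}. For curves with cusps it is
false \cite{Mo,ADK}.

The complement of a plane algebraic curve has two classical properties. It
is a Stein manifold, and its fundamental group is abelian if the curve is
nodal. The purpose of this paper is to carry both over to symplectic curves
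of every degree and genus, without any appeal to isotopy. We begin with the
symplectic version of Zariski's problem.

\begin{theorem}\label{Zariski}
Let $J$ be a tame almost complex structure on $\PP$, and let $B$ be a closed
$J$-holomorphic curve whose only singularities are nodes. Then
$\pi_1(\PP\setminus B)$ is abelian. Thus it is isomorphic to
$\Z^r/\Z(d_1,\dots,d_r)$, where $d_1,\dots,d_r$ are the degrees of the
irreducible components of $B$.
\end{theorem}

In particular, the complement of an embedded symplectic surface of degree
$d$ has fundamental group $\Z/d$. For algebraic curves the theorem was
stated by Zariski \cite{Za} and proved by Fulton \cite{Fu} and Deligne
\cite{De}; another proof is due to Nori \cite{No}. To our knowledge, in the
symplectic category it was available only as a consequence of the isotopy
theorems above, even for smooth curves.

The second theorem allows arbitrary singularities. It therefore covers
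curves which are not isotopic to algebraic ones.

\begin{theorem}\label{Stein}
Let $J$ be a tame almost complex structure on $\PP$, and let $C$ be a closed
$J$-holomorphic curve.

{\rm(i)} Every compact subset of $\PP\setminus C$ has a neighborhood
carrying a smooth strictly $J$-plurisubharmonic function.

{\rm(ii)} If $J$ is integrable near $C$, then $\PP\setminus C$ has a
strictly $J$-plurisubharmonic exhausting Morse function $\varphi$ with
finitely many critical points, and $-d(d\varphi\circ J)$ extends to a
symplectic form on $\PP$ taming $J$.
\end{theorem}

\begin{corollary}\label{Weinstein}
Let $J$ and $C$ be as in Theorem \ref{Stein}. Suppose that each singular
point of $C$ is a node or has a neighborhood where $J$ is integrable. Then
$\PP\setminus C$ is the interior of a compact manifold built from handles of
index at most $2$. If $C$ is smooth, then $(\PP\setminus C,\omega)$ has a
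Liouville field which is gradient-like for an exhausting Morse function with
finitely many critical points, so its large sublevel sets are Weinstein
domains.
\end{corollary}

Giroux \cite{Gi} proved the Weinstein property for complements of
Donaldson's hypersurfaces of large degree. Examples of Auroux in the
$4$-torus, given in the same paper, show that it fails for general
symplectic hyperplane sections. We do not solve the isotopy problem here,
and we do not decide whether the integrability assumption in (ii) can be
dropped.

The paper is arranged as follows. Section 2 recalls the Levi form and
constructs neighborhoods of closed curves. Section 3 describes the
perturbations of a closed curve. In Section 4 we show that a counterexample
to Theorem \ref{Zariski} or \ref{Stein} would produce a noncompact manifold
in which closed curves cannot escape to infinity. Section 5, the main part
of the paper, shows that no such manifold exists.

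To state this precisely, let $\pi:Y\to\PP$ be a local diffeomorphism of a
connected manifold $Y$. A structure on $Y$ is called tame if it is tamed by
$\pi^*\omega$. The degree of a closed curve in $Y$ is its
$\pi^*\omega$-area, where lines have area 1. Let $C\subset Y$ be an
irreducible closed curve for a tame structure $J_0$, and let $W\Subset Y$ be
an open neighborhood of $C$. We say that {\it the curves of $Y$ are
confined} if the following holds. For every tame $J$ equal to $J_0$ outside
$W$, and for all $d$ and $g$, some compact subset of $Y$ contains all
irreducible closed $J$-holomorphic curves which meet $C$ and have degree at
most $d$ and genus at most $g$.

\begin{theorem}\label{key}
If the curves of $Y$ are confined, then $\pi$ is a diffeomorphism.
\end{theorem}

The proof resembles an argument of Sukhov and Tumanov \cite{ST}. They express
the tangency of all nearby Bishop discs to a real hypersurface as a moment
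condition, and then differentiate this condition once more. The least
regular term of the derivative is a local invariant, the Levi determinant,
which is thereby forced to vanish. We consider a closed curve
which reaches the highest possible level of a function without critical
points. Its tangency to that level again gives a moment condition. The least
regular term of the second variation is now a pole at a cusp of the curve,
and counting zeros shows that the residues cannot all vanish.

The role of cusps was discovered by Shevchishin \cite{Sh1}. He showed that
they turn into saddles the critical points of the projection from the moduli
space of curves to a generic path of structures. Propositions \ref{generic}
and \ref{saddle} are a version of his result for the evaluation map, and we
prove them in full. Spheres were deformed inside convex manifolds by McDuff
\cite{Mc} and inside Riemann domains by Ivashkovich and Shevchishin
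\cite{IS}. The use of an immersed tubular neighborhood in Section 4.2 comes
from Nori \cite{No}. What makes arbitrary genus accessible here is that we
never follow a curve through a degeneration. We work with confined curves of
least degree, which cannot break or become multiple. This avoids the
multiple components that are the main difficulty in the isotopy problem.

\section{Preliminaries}

All manifolds and almost complex structures are $C^\infty$. Unless they are
curves, almost complex manifolds have complex dimension 2.

\subsection{The Levi form and normal coordinates}

A {\it disc} is a $J$-holomorphic map $f$ defined near $0\in\C$. We write
$f'(0)$ for its derivative along the real axis. Every tangent vector $\xi$
equals $f'(0)$ for some disc $f$. For a real function $\varphi$ put
\[
L\varphi(\xi)=-d(d\varphi\circ J)(\xi,J\xi)=\Delta(\varphi\circ f)(0),
\qquad |d\varphi|_\xi=|\nabla(\varphi\circ f)(0)|;
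\]
see \cite{DS}. The function $\varphi$ is strictly plurisubharmonic at a
point if the Levi form $L\varphi$ is positive definite there. We have
\begin{equation}\label{chain}
L(\chi\circ\varphi)(\xi)=\chi'L\varphi(\xi)+\chi''|d\varphi|_\xi^2 .
\end{equation}
At a critical point, $L\varphi(\xi)$ is the sum of the values of the real
Hessian on $\xi$ and $J\xi$.

In coordinates $Z\in\C^2$ with $J(0)=J_{st}$, discs satisfy
$f_{\bar\zeta}=A(f)\overline{f_\zeta}$, where the matrix $A$ vanishes at
$0$. A quadratic change of coordinates also gives $A_Z(0)=0$. This is the
pointwise case of the normal form of \cite{ST}; see \cite[Lemma 3.2]{DS}. We
may further assume that a given Hermitian metric is Euclidean at $0$. We
call such coordinates {\it normal}. On a compact manifold they can be chosen
at all points with uniform bounds. Differentiating the equation, we find for
every disc $k$ with $k(0)=v$ near $0$ that
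\begin{equation}\label{normal}
k_{\bar\zeta}(0)=O(|v|\,|k'(0)|),\qquad
k_{\zeta\bar\zeta}(0)=O(|v|\,|k'(0)|^2).
\end{equation}

\subsection{Neighborhoods of a closed curve}

An irreducible closed curve is the image of a simple (somewhere injective)
$J$-holomorphic map of a closed connected Riemann surface. Its genus is the
genus of that surface. A closed curve is a finite union of irreducible ones.
It has finitely many singular points. For these facts, the adjunction
inequality and the similarity principle we refer to \cite{MS}. For Gromov
compactness and the monotonicity lemma we refer to \cite{Hu}.

\begin{lemma}\label{integrable}
Let $C\subset\PP$ be a closed curve for a tame structure $J$. Suppose that
each singular point is a node or has a neighborhood where $J$ is integrable.
Then $C$ is holomorphic for a tame structure which is integrable near $C$.
\end{lemma}

\begin{proof}
Two close linear complex structures $J_0,J_1$ are joined by
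$P_t(-P_t^2)^{-1/2}$, where $P_t=(1-t)J_0+tJ_1$. This path preserves their
common invariant planes. Since tameness is an open condition, we can patch
close structures and keep $C$ holomorphic. At a node take coordinates in
which the branches are the axes and $J(0)=J_{st}$, and patch in $J_{st}$.
Then $J$ is integrable near all singular points.

Remove from $C$ a small neighborhood of the singular points. We obtain a
compact bordered surface $C'$ whose boundary collars lie where $J$ is
integrable and have holomorphic tubular neighborhoods. Every
$\dbar$-operator on a line bundle over a Riemann surface is integrable. So
the holomorphic structure of the normal bundle over the collars extends over
$C'$. After shrinking the collars, extend their tubular neighborhoods to a
tubular neighborhood of $C'$ whose differential is complex linear along the
zero section. It carries the complex structure of the normal bundle to an
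integrable structure which equals $J$ at the points of $C'$ and near the
collars. Patch this structure with $J$.
\end{proof}

\begin{lemma}\label{positive}
Let $C$ be a closed curve in a complex surface, with $C\cdot C_i>0$ for
every irreducible component $C_i$. Then $\cO(C)$ has a Hermitian metric of
positive curvature near $C$. If $s$ is the canonical section, then
$-\log\|s\|^2$ is strictly plurisubharmonic and has no critical points in a
deleted neighborhood of $C$.
\end{lemma}

\begin{proof}
The bundle $\cO(C)|_C$ is ample, so the sections of a power embed $C$ in a
projective space. Extend these sections locally, and patch the resulting
Fubini--Study weights by a partition of unity which is constant near the
singular points. The curvature is positive on the Zariski tangent spaces of
$C$. Adding a large multiple of $\|s\|^2$ to the weight makes it positive
definite along $C$. Finally, $|d\log\|s\|^2|\to\infty$ at $C$ by the
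\L ojasiewicz gradient inequality.
\end{proof}

\section{Closed curves and the linearized equation}

In this section and in Section 5, $Y$, $J_0$, $C$ and $W$ are as in the
introduction. A curve of degree $d$ in $Y$ has first Chern number $3d$. By
the adjunction inequality, $C\cdot C>0$.

\subsection{The normal operator}

Let $u:(\Sigma,j)\to(Y,J)$ be a simple curve of degree $d$ and genus $g$.
Infinitesimal perturbations $(v,\dot j,\dot J)$ of $(u,j,J)$ satisfy
\begin{equation}\label{lin}
Dv+\tfrac12 J\,du\,\dot j+\tfrac12\dot J\,du\,j=0,
\end{equation}
where $D$ is a real linear Cauchy--Riemann operator on $u^*TY$. We use the
following facts from \cite{IS} and \cite[Section 3]{We1}.

\medskip
(1) In a holomorphic coordinate $z$ centered at any point,
$du=z^k\alpha$, where $\alpha$ is smooth, complex linear and nonvanishing.
We call $k$ the order of the point and denote the sum of all orders by
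$\kappa$. Thus the tangent lines of $u$ extend to a smooth line subbundle
$T\subset u^*TY$. The quotient $N$ has degree $3d+2g-2-\kappa$. We write
$v^N$ for the projection of $v$ to $N$.

(2) We have $D(du(\xi))=du\circ\dbar\xi$ for vector fields $\xi$. Hence $D$
induces an operator $D^N=\dbar+\beta$ on $N$, where $\beta$ is antilinear
and of order zero. The real index of $D^N$ is $m-2\kappa$, where
$m=2(3d+g-1)$.

(3) The linearization of the Cauchy--Riemann equation in $(u,j)$ is
surjective if and only if $D^N$ is. Such a curve is called {\it regular}.
Near a regular curve the moduli space is a manifold of dimension $m$. Every
smooth solution $(v,\dot j,0)$ of (\ref{lin}) is then the derivative of a
smooth family of $J$-holomorphic curves, and $v\mapsto v^N$ maps these
solutions onto $\ker D^N$.
\medskip

By the similarity principle, a nontrivial solution of a real linear
Cauchy--Riemann equation with bounded coefficients on a line bundle has
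isolated zeros of positive multiplicity. The cokernel of $D^N$ consists of
such solutions on $T^*\Sigma\otimes N^*$, and
\begin{equation}\label{degree}
\deg(T^*\Sigma\otimes N^*)=\kappa-3d .
\end{equation}
In particular, immersed curves are regular \cite{HLS}.

Take coordinates at $u(0)$ with $J(0)=J_{st}$. At a point of order $k$ we
have $u=az^{k+1}+O(|z|^{k+2})$ with $a\ne0$. If $k=1$, then
$u_{\bar z}=O(|z|^3)$, and therefore
\begin{equation}\label{cusp}
u=az^2+bz^3+O(|z|^4).
\end{equation}
We call the point an {\it ordinary cusp} if $a$ and $b$ are independent over
$\C$. Let $u^{(l)}$ denote the $l$-th derivative along a real coordinate
axis of $\Sigma$, computed in a chart of $Y$. For any choice of smooth
charts, $u^{(k+1)}$ spans the complex line $T$ at a point of order $k$. A
point of order 1 is not an ordinary cusp exactly when $u^{(3)}$ lies in the
complex line spanned by $u^{(2)}$.

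\subsection{Parametrization of curves}

Let $\cJ$ be a separable Banach manifold of smooth tame structures which are
close to $J_0$ and equal to $J_0$ outside $W$, modelled on Floer's
$C_\varepsilon$-space. We choose it so that every smooth perturbation with
compact support in $W$ is a $C^\infty$-limit of tangent vectors. Let $\cU$
be the space of pairs $(J,u)$, where $J\in\cJ$ and $u$ is a simple
$J$-holomorphic curve meeting $W$, taken up to reparametrization. Then $\cU$
is a countable union of separable Banach manifolds. The projection
$\cU\to\cJ$ is Fredholm of index $m$, and its regular points are the regular
curves. The tangent space of $\cU$ is given by (\ref{lin}) modulo
reparametrizations. Each marked point adds 2 to the index. See
\cite[Chapter 4]{We2} for all of this.

We shall need to check that certain finite systems of functions on these
manifolds have independent differentials. The differentials are continuous
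in a $C^l$ norm of $\dot J$. By density, the check may therefore be done
with arbitrary smooth $\dot J$ compactly supported in $W$.

\begin{lemma}\label{jets}
Let $(J,u)\in\cU$, let $z_1,\dots,z_r\in\Sigma$ be distinct, and let
$l\ge0$. Then (\ref{lin}) has a smooth solution $(v,0,\dot J)$ with
arbitrarily prescribed $v^{(k)}(z_i)$, $0\le k\le l$, such that $\dot J$ has
compact support in $W\setminus\{u(z_1),\dots,u(z_r)\}$.
\end{lemma}

\begin{proof}
Near $z_i$ the equation $Dv=0$ has a solution $v=z^ke+o(|z|^k)$ for every
$k$ and every vector $e$. Indeed, $v/z^k$ has to satisfy a Cauchy--Riemann
equation with bounded coefficients. On a small disc this equation is solved,
with a prescribed value at the center, by means of the Cauchy--Green
operator. So local solutions realize all the prescribed derivatives.

Choose a small disc $O\subset\Sigma$ of injective immersed points which
avoids the $z_i$ and is mapped into $W$. Choose a smaller disc
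$O'\Subset O$. The adjoint of $D$ has the unique continuation property. By
the Lax--Malgrange approximation theorem \cite{Ma}, solutions on small discs
around the $z_i$ are $C^\infty$-limits of solutions on
$\Sigma\setminus\overline{O'}$. The space of prescribed derivatives has
finite dimension, so the latter solutions realize all of it. Cut such a
solution off inside $O$. Then $Dv$ has compact support in $O$. Since $u$
embeds $O$ away from the rest of the curve, $Dv=-\frac12\dot J\,du\,j$ for a
suitable $\dot J$ supported near $u(O)$.
\end{proof}

\begin{corollary}\label{start}
For all $J$ in a nonempty open subset of $\cJ$ there is a simple
$J$-holomorphic curve homologous to $C$.
\end{corollary}

\begin{proof}
By Lemma \ref{jets}, the equation $u^{(1)}(z)=0$ defines a submanifold of
codimension 4 in the space of curves with one marked point $z$. It projects
to $\cU$ with index $-2$. By the Sard--Smale theorem, immersed curves are
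dense in $\cU$. Take one near $(J_0,C)$. It is regular, so it persists for
all nearby structures.
\end{proof}

\section{Confinement of curves: two constructions}

\subsection{Complements of local maximum sets}

Following S\l odkowski \cite{Sl}, we call a nonempty compact set $K$ a
{\it local maximum set} if the following holds for all $p\in K$: no smooth
function which is strictly plurisubharmonic at $p$ has a local maximum on
$K$ at $p$. The next lemma is a standard duality argument. For complex
manifolds see Sibony \cite{Sib}.

\begin{lemma}\label{duality}
Let $Q$ be a compact set in an almost complex manifold. Then either some
smooth function is strictly plurisubharmonic near $Q$, or $Q$ contains a
local maximum set.
\end{lemma}

\begin{proof}
Regard the Levi forms of smooth functions as continuous functions on the
unit tangent bundle over $Q$. Suppose that none of them is positive. By the
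Hahn--Banach theorem there is a probability measure $\mu$ on this bundle
with $\int L\varphi\,d\mu=0$ for all $\varphi$. Let $K$ be the projection of
its support.

Suppose that $\varphi$ is strictly plurisubharmonic at $p\in K$ and has a
local maximum on $K$ at $p$. Subtract a small multiple of $|Z|^2$ and add a
constant. We obtain a function $\varphi$ which is strictly plurisubharmonic
on a small closed ball centered at $p$, positive at $p$, and negative on the
part of $K$ near the boundary sphere. Let $\chi$ be smooth and convex, with
$\chi=0$ on $(-\infty,0]$ and $\chi'>0$ on $(0,\infty)$. Cut
$\chi\circ\varphi$ off near that sphere and extend it by zero. By
(\ref{chain}), its Levi form is nonnegative over $K$ and positive near $p$.
Its integral against $\mu$ is then positive, a contradiction.
\end{proof}

\begin{lemma}\label{subcurve}
Let $S$ be a closed curve, and let $W$ be an open set which meets every
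irreducible component of $S$. Then some smooth function is strictly
plurisubharmonic near $S\setminus W$.
\end{lemma}

\begin{proof}
Otherwise $S\setminus W$ contains a local maximum set $K$. It has no
isolated points, as the function $|Z|^2$ shows. So $K$ meets a connected
component of the smooth part of $S$, and it does not contain that component.
Hence in some holomorphic chart of the smooth part there is a point
$a\notin K$ with a nearest point $p\in K$. The strictly subharmonic function
$|\zeta-a|^{-2}$ has a local maximum on $K$ at $p$. Extend it smoothly and
add a large multiple of the squared distance to $S$. The Levi form of that
squared distance at $p$ is nonnegative, with kernel $T_pS$. So the sum is
strictly plurisubharmonic at $p$, a contradiction.
\end{proof}

The next lemma replaces Oka's lemma on the boundary distance. An inequality
of the same form for smooth Levi convex boundaries appears in \cite{DS}.

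\begin{lemma}\label{Oka}
Let $K$ be a local maximum set in $(\PP,J)$, and let $\delta$ be the
distance to $K$ in a $J$-Hermitian metric. There are $\delta_0,c_0>0$ with
the following property. Let $f$ be a disc with $0<\delta(f(0))<\delta_0$,
and put $\xi=f'(0)$. Let $h$ be a smooth function such that
$-\log\delta\circ f\le h$ near $0$, with equality at $0$. Then
\[
\Delta h(0)\ge-c_0|\xi|\,\bigl(|\xi|+|\nabla h(0)|\bigr).
\]
\end{lemma}

\begin{proof}
Use normal coordinates at $f(0)$, and let $v\in K$ be a nearest point. Put
$\Phi(p,q)=-\log\dist(p,q)$. The squared distance is smooth near the
diagonal, and $\dist(p,p+V)^2$ differs from the metric tensor at $p$,
evaluated on $V$, by $O(|V|^3)$. Hence
\[
\Phi(p,p+V)=-\log|V|+R(p,V),
\]
where at $p=0$
\begin{equation}\label{R}
R_p,\ R_{pp},\ R_V=O(1),\qquad R_{pV},\ R_{VV}=O(1/|V|).
\end{equation}
Put $\lambda=\langle\xi,v\rangle/|v|^2$, so that $|\lambda||v|\le|\xi|$. The
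function $\Phi(f(\zeta),v)-h(\zeta)$ has a maximum at $0$, so its gradient
vanishes there. This gives
\begin{equation}\label{lambda}
|\lambda|\le|\nabla h(0)|+O(|\xi|).
\end{equation}

Let $H$ be the $J(v)$-complex line in the kernel of $d_q\Phi(0,v)$. By
(\ref{R}) and the relation $J(v)=J_{st}+O(|v|)$, it makes an angle $O(|v|)$
with the Hermitian orthogonal complement of $v$. So there is $\eta\in H$
with $\eta=\xi-\lambda v+O(|v||\xi|)$. Take a disc $k$ with $k(0)=v$ and
$k'(0)=\eta$; if $\eta=0$, let $k$ be constant. We claim that
\begin{equation}\label{compare}
\Delta\bigl(\Phi(f,k)-h\bigr)(0)\le0 .
\end{equation}
This is clear if $\eta=0$. Otherwise choose a smooth function $\zeta(q)$
near $v$ with $\zeta(k(\tau))=\tau$, and put
\[
\varphi(q)=\Phi(f(\zeta(q)),q)-h(\zeta(q)).
\]
Then $\varphi\le0$ on $K$ near $v$, $\varphi(v)=0$, and
$d\varphi(v)=d_q\Phi(0,v)$. The left side of (\ref{compare}) is
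$L\varphi(\eta)$. If it were positive, then by (\ref{chain}) the function
$e^{\Lambda\varphi}$ would be strictly plurisubharmonic at $v$ for large
$\Lambda$. This is impossible, and (\ref{compare}) follows.

Put $V=k-f$. By (\ref{normal}), at the origin we have
$f_{\bar\zeta}=f_{\zeta\bar\zeta}=0$ and
\[
V=v,\quad V_\zeta=-\lambda v+O(|v||\xi|),\quad
V_{\bar\zeta}=O(|v||\xi|),\quad V_{\zeta\bar\zeta}=O(|v||\xi|^2).
\]
Now $\Delta\log|V|(0)$ is the sum of a term $O(|V_{\zeta\bar\zeta}|/|v|)$
and a quadratic form with bounded coefficients in
$(V_\zeta,V_{\bar\zeta})/|v|$. This form vanishes at $(-\lambda v,0)/|v|$,
because $\log|v-\lambda\zeta v|$ is harmonic. Hence
$\Delta\log|V|(0)=O(|\xi|(|\xi|+|\lambda|))$. By (\ref{R}) and
$|\lambda||v|\le|\xi|$, the same bound holds for $\Delta R(f,V)(0)$.
Together with (\ref{lambda}) and (\ref{compare}), this proves the lemma.
\end{proof}

\begin{proposition}\label{confine1}
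Let $J_0$ be a tame structure on $\PP$, let $C$ be an irreducible closed
curve, and let $K$ be a local maximum set disjoint from $C$. Let $Y$ be the
component of $\PP\setminus K$ containing $C$. Then the curves of $Y$ are
confined, for any neighborhood $W\Subset Y$ of $C$.
\end{proposition}

\begin{proof}
Let $J$ be tame and equal to $J_0$ outside $W$. Then $K$ is also a local
maximum set for $J$. Suppose that $u_n:\Sigma_n\to Y$ are curves of bounded
degree and genus whose distances to $K$ tend to zero. By Gromov compactness
in $\PP$, we may assume that their images converge to a closed curve $S$.
Each component of $S$ has positive degree, so it meets $C\subset W$.

By Lemma \ref{subcurve} there are an open set $U\supset S\setminus W$ and a
function $\varphi\ge0$ which is strictly plurisubharmonic near
$\overline U$. For large $\Lambda$, formula (\ref{chain}) shows that
$\Psi=e^{\Lambda\varphi}$ satisfies
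\begin{equation}\label{Psi}
L\Psi(\xi)\ge(c_0+1)|\xi|^2+c_0|\xi|\,|d\Psi|_\xi
\quad\text{on }\overline U .
\end{equation}
For large $n$, the compact set $E_n=\Sigma_n\setminus u_n^{-1}(W)$ is mapped
into $U$. It is a proper subset of $\Sigma_n$, so there is a strictly
subharmonic function $\theta$ near $E_n$. Let $z$ be a maximum point on
$E_n$ of
\[
-\log\delta\circ u_n+\Psi\circ u_n+\varepsilon\theta .
\]
Suppose that $\delta(u_n(z))<\delta_1:=\min(\delta_0,\dist(\overline W,K))$.
Then $z$ is an interior point of $E_n$. Apply Lemma \ref{Oka} with
$h=\mathrm{const}-\Psi\circ u_n-\varepsilon\theta$. In view of (\ref{Psi}),
we obtain at $z$
\[
|\xi|^2+\varepsilon\Delta\theta\le c_0\varepsilon|\xi||\nabla\theta|,
\qquad\text{hence}\qquad
\Delta\theta\le\tfrac14c_0^2\varepsilon|\nabla\theta|^2 .
\]
For small $\varepsilon$ the last inequality fails everywhere on $E_n$. So
$\delta(u_n(z))\ge\delta_1$. Letting $\varepsilon\to0$, we get
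$\delta\circ u_n\ge\delta_1\exp(-\sup_U\Psi)$ on $E_n$, and hence on
$\Sigma_n$. This contradicts the choice of $u_n$.
\end{proof}

\subsection{Coverings of the complement of a nodal curve}

Let $B=B_1\cup\dots\cup B_r$ be a nodal curve for a tame structure $J_0$ on
$\PP$ which is integrable near $B$. The normalization $\tilde B_i$ of $B_i$
is immersed. Its normal bundle has degree $3d_i+2g_i-2>0$, where $g_i$ is
its genus. Choose a thin immersed tubular neighborhood $\tau_i:U_i\to\PP$
such that $\tau_i^{-1}(B)$ consists of the zero section $\tilde B_i$ and the
fibers over the preimages of the nodes. Give $U_i$ the induced complex
structure. By Lemma \ref{positive}, after shrinking $U_i$ there is a
strictly plurisubharmonic function $\varphi_i$ on $U_i\setminus\tilde B_i$
which tends to $+\infty$ at $\tilde B_i$, and such that
$\{\varphi_i\ge0\}\cup\tilde B_i$ is compact.

The set $U_i^*=U_i\setminus\tau_i^{-1}(B)$ is an oriented bundle of
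punctured discs over a connected surface. So the loop $\mu_i$ in its fiber
is central in $\pi_1(U_i^*)$.

Let $p:Y^*\to\PP\setminus B$ be a connected covering. Let $Y$ be the space
of germs, at points $q\in\PP$, of sections of $p$ over $V\setminus B$, where
$V$ is a neighborhood of $q$. If $V$ is connected, so is $V\setminus B$, and
two sections over it coincide either everywhere or nowhere. Hence $Y$ is a
Hausdorff manifold with a local diffeomorphism $\pi:Y\to\PP$. It contains
$Y^*$ as a dense subset, so it is connected. We pull $J_0$ and the
Fubini--Study metric back to $Y$.

\begin{proposition}\label{confine2}
Let $C\subset Y$ be an irreducible closed curve. Then the curves of $Y$ are
confined, for any neighborhood $W\Subset Y$ of $C$.
\end{proposition}

\begin{proof}
Put $P_i=\{(a,y)\in U_i\times Y:\tau_i(a)=\pi(y)\}$. Each component of $P_i$
restricts to a connected covering of $U_i^*$. Since $\mu_i$ is central,
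either all its lifts to this covering are closed or none is. In the second
case we call the component {\it ramified}. A ramified component has no
points over $\tilde B_i$.

Let $P$ be the disjoint union of the ramified components for all $i$. The
functions $\varphi_i$ define a smooth strictly plurisubharmonic function
$\varphi$ on $P$. The projection $\mathrm{pr}:P\to Y$ is a local
diffeomorphism, and it is proper on $\{\varphi\ge0\}$. Choose $c>0$ with
$\varphi\le c$ on $\mathrm{pr}^{-1}(\overline W)$, and put
\[
Y_c=Y\setminus\mathrm{pr}(\{\varphi>c\}).
\]
Let $J$ be tame and equal to $J_0$ outside $W$. Then every closed
$J$-holomorphic curve lies in $Y_c$. Otherwise $\varphi$ would attain a
maximum greater than $c$ on the preimage of the curve in $P$. Near the
maximum point this preimage contains a nonconstant $J_0$-holomorphic disc,
and we would contradict the maximum principle.

Next we find $\varepsilon>0$ such that for every $y\in Y_c$ the ball of
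radius $\varepsilon$ around $\pi(y)$ lifts to $Y$ through $y$. Cover $\PP$
by finitely many coordinate bidiscs $V$ in which $B$ is a union of at most
two axes. Let $Y'$ be a component of $\pi^{-1}(V)$. The group
$\pi_1(V\setminus B)$ is abelian and generated by the meridians of the axes.
Let $B'$ be the union of those axes whose meridians act nontrivially on the
covering $Y'\cap Y^*$. By the definition of $Y$, the map
$Y'\to V\setminus B'$ is a covering.

Given $y\in Y_c$, choose $V$ containing a ball of fixed radius around
$\pi(y)$, and choose $Y'$ containing $y$. Suppose that $\pi(y)$ is within
$\varepsilon$ of $B'$. Then $\pi(y)=\tau_i(a)$ for some $i$ and some $a$ at
distance $O(\varepsilon)$ from $\tilde B_i$, with $(a,y)$ in a ramified
component. For small $\varepsilon$ this gives $\varphi_i(a)>c$, which is
impossible. So the ball of radius $\varepsilon$ lies in $V\setminus B'$, and
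it lifts.

The geometry of $J$ is uniformly bounded on the lifted balls. By the
monotonicity lemma, a curve of degree at most $d$ contains a bounded number
of points at mutual distances at least $\varepsilon/4$. If the curve is
connected and meets $C$, then each of its points is reached from $C$ by a
bounded number of steps of length at most $\varepsilon/2$ between points of
$Y_c$. The $\varepsilon/2$-neighborhood of a subset of $Y_c$ which is
relatively compact in $Y$ is again relatively compact, because it is covered
by finitely many lifted balls of radius $3\varepsilon/4$. By induction on
the number of steps, all these curves lie in one compact set.
\end{proof}

\section{Analysis of the tangency condition}

Suppose that $Y$ is not compact. Then it carries a smooth function $\rho$
without critical points \cite{Hi}. For a simple curve $u$ with a marked
point $x\in\Sigma$ put
\[
F(u,x)=\rho(u(x)).
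\]
We call $(u,x)$ {\it extremal} if it is a local maximum of $F$ on the moduli
space of marked $J$-holomorphic curves, with $J$ fixed. We shall show that
for generic $J$ no curve meeting $W$ is extremal.

\subsection{The moment condition}

Let $(u,x)$ be extremal, with $u$ regular, and let $k\ge0$ be the order of
$x$. The function $\rho\circ u$ has a maximum at $x$. Its term
$d\rho(az^{k+1})$ is harmonic and so must vanish. Therefore
\begin{equation}\label{tangent}
d\rho|_{T_x}=0 .
\end{equation}
Thus $d\rho$ induces a nonzero real linear functional $\ell$ on $N_x$.

\begin{lemma}\label{moment}
There is an integrable section $\psi$ of $T^*\Sigma\otimes N^*$ such that
\begin{equation}\label{rep}
\ell(\eta(x))=\Re\int_\Sigma\psi\wedge D^N\eta
\end{equation}
for all smooth sections $\eta$ of $N$. It is smooth on
$\Sigma\setminus\{x\}$ and has at most $\kappa-3d+1$ zeros there.
\end{lemma}

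\begin{proof}
The differential of $F$ vanishes at $(u,x)$. By (3) of Section 3.1, the
functional $\eta\mapsto\ell(\eta(x))$ vanishes on $\ker D^N$. For $p>2$ it
is continuous on $W^{1,p}$, and $D^N:W^{1,p}\to L^p$ is onto. So the
functional factors through $D^N$. This gives (\ref{rep}) with
$\psi\in L^{p/(p-1)}$. Since $\ell\ne0$, we have $\psi\ne0$.

Let $\sigma$ be the canonical section of $\cO(x)$. Apply (\ref{rep}) to
$\eta=\sigma\eta'$, where $\eta'$ is a section of $N\otimes\cO(-x)$. The
left side is zero, and the operator $\sigma^{-1}\beta\sigma$ is bounded.
Hence $\sigma\psi$ is a weak solution of a real linear Cauchy--Riemann
equation on $T^*\Sigma\otimes N^*\otimes\cO(x)$. The coefficients are
bounded, and they are smooth away from $x$. By (\ref{degree}) this bundle
has degree $\kappa-3d+1$. The lemma follows from elliptic regularity and the
similarity principle.
\end{proof}

\subsection{Singularities of an extremal curve}

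\begin{proposition}\label{generic}
For $J$ in a residual subset of $\cJ$, every simple curve $u$ meeting $W$ is
regular and has the following property. If $(u,x)$ is extremal, then
$du(x)\ne0$ and all critical points of $u$ are ordinary cusps.
\end{proposition}

\begin{proof}
Regularity follows from the Sard--Smale theorem, so we consider only regular
curves. Call $(J,u,x)$ bad if it is extremal and violates the conclusion.
Let $z_1,\dots,z_r$ be the critical points of $u$, of orders
$k_1,\dots,k_r$. After renumbering, one of the following holds:

(A) $x=z_1$;

(B) $x$ is not critical, and $k_1\ge2$;

(C) $x$ is not critical, all $k_i=1$, and $z_1$ is not an ordinary cusp.

\noindent
Fix $d$, $g$, $r$, the $k_i$ and the case; there are countably many choices.
Mark the points $z_i$ as well as $x$. The bad triples then form a subset of
a Banach manifold which submerses to $\cJ$. The fibers have dimension $m+2r$
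in case (A) and $m+2r+2$ in the other cases. We show that, near each of its
points, the bad set lies in a submanifold whose codimension exceeds the
dimension of the fibers. By separability and the Sard--Smale theorem, its
projection to $\cJ$ is then meager.

Fix a bad point, and let $\eta_1,\dots,\eta_n$ be a basis of $\ker D^N$.
Here $n=m-2\kappa$. On the space of curves with the single marked point $x$,
choose local vector fields $X_1,\dots,X_n$ which are tangent to the fibers
over $\cJ$ and whose normal parts at the given point are
$\eta_1,\dots,\eta_n$. All nearby bad points satisfy the following real
equations.

(a) $u^{(l)}(z_i)=0$ for $1\le l\le k_i$ ($4\kappa$ equations).

(b) $d\rho(e)=d\rho(Je)=0$, where $e=u^{(k+1)}(x)$ and $k$ is the order of
$x$ (2 equations, by (\ref{tangent})).

(c) In case (C) only: $u^{(3)}(z_1)$ lies in the complex line spanned by
$u^{(2)}(z_1)$ (2 equations).

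(d) $X_\nu F=0$ for $1\le\nu\le n$ ($m-2\kappa$ equations).

\noindent
The total is $m+2\kappa+2$, and it is $m+2\kappa+4$ in case (C). We have
$\kappa\ge r$, and $\kappa>r$ in case (B). So in every case the total
exceeds the dimension of the fibers.

It remains to check that the differentials are independent. The equations
remain true when the given marked curve is reparametrized. So we may compute
with any solutions of (\ref{lin}). The differentials of (a), (b) and (c) are
independent by Lemma \ref{jets}, because $d\rho\ne0$. They vanish on the
perturbations $(0,0,\dot J)$ for which $\dot J=0$ along $u(\Sigma)$ and the
marked points are fixed. It suffices to show that the differentials of (d)
are independent on these perturbations.

Let $O$ be a disc as in the proof of Lemma \ref{jets}, avoiding all marked
points. Let $J_s$ be a path with derivative $\dot J$ which equals $J$ on
$u(\Sigma)$ and outside a small neighborhood of $u(O)$. Then $u$ is
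$J_s$-holomorphic, and the bundles $T$ and $N$ do not change. The normal
operator $D^N_s$ has derivative
\[
\gamma:\eta\mapsto\tfrac12\bigl((\nabla_\eta\dot J)\,du\,j\bigr)^N .
\]
We may prescribe the normal derivative of $\dot J$ along $u(O)$. Hence
$\gamma$ can be any real linear bundle map $N\to\Lambda^{0,1}\otimes N$ with
compact support in $O$.

At $(J_s,u,x)$ the normal part $\eta_\nu(s)$ of $X_\nu$ lies in
$\ker D^N_s$. By (\ref{tangent}) and (\ref{rep}),
\[
X_\nu F=\ell\bigl(\eta_\nu(s)(x)\bigr)
=\Re\int_\Sigma\psi\wedge(D^N-D^N_s)\eta_\nu(s).
\]
Its derivative at $s=0$ is $-\Re\int\psi\wedge\gamma\eta_\nu$. A nontrivial
real linear combination $\eta$ of the $\eta_\nu$ has isolated zeros, and so
does $\psi$. Therefore $\Re\int\psi\wedge\gamma\eta\ne0$ for some $\gamma$.
This is the required independence.
\end{proof}

\subsection{The second variation of $F$}

\begin{proposition}\label{saddle}
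Let $u$ be a regular simple curve all of whose critical points are ordinary
cusps, and let $du(x)\ne0$. Then $(u,x)$ is not extremal.
\end{proposition}

\begin{proof}
Suppose that it is. The curve has $\kappa$ cusps, while the section $\psi$
of Lemma \ref{moment} has at most $\kappa-3d+1<\kappa$ zeros. So
$\psi(z_0)\ne0$ at some cusp $z_0$. Choose coordinates centered at $z_0$ and
$u(z_0)$ in which (\ref{cusp}) holds. Let $\chi$ be a real cutoff function
which equals 1 near $z_0$ and whose support contains neither $x$ nor any
other cusp. For $t\in\C$, let $\xi$ be the real vector field on
$\Sigma\setminus\{z_0\}$ with complex coordinate $t\chi(z)/z$.

By (1) of Section 3.1, the section $v=du(\xi)$ is smooth at $z_0$. By
(\ref{cusp}),
\begin{equation}\label{v}
v=t(2a+3bz)+O(|z|^2).
\end{equation}
The form $\dbar\xi$ vanishes near $z_0$, and $Dv=du\circ\dbar\xi$. So
$(v,\dot j,0)$ solves (\ref{lin}) with $\dot j=2j\,\dbar\xi$. Since $u$ is
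regular, there is a smooth family $(u_s,j_s)$ of $J$-holomorphic curves with
$u_0=u$ and $\dot u=v$. Dots denote derivatives at $s=0$.

Let $\phi_s$ be the local flow of $\xi$, and put
$\tilde u_s=u_s\circ\phi_{-s}$. For small $s$ this map is defined on any
given compact subset of $\Sigma\setminus\{z_0\}$. Its first derivative at
$s=0$ is $v-du(\xi)=0$. Therefore its second derivative $w$ is a well
defined section of $u^*TY$ over $\Sigma\setminus\{z_0\}$. Differentiate the
Cauchy--Riemann equation for $\tilde u_s$ twice. Since the first derivative
of $\tilde u_s$ vanishes, $Dw$ takes values in $T$. Thus
\[
D^Nw^N=0\quad\text{on }\Sigma\setminus\{z_0\}.
\]
Near $z_0$, in coordinates, $w=\ddot u-2\xi v+\xi\xi u=\ddot u-\xi v$. The
term $\ddot u$ is smooth, and (\ref{v}) gives $\xi v=3t^2b/z+O(1)$. Hence,
in a trivialization of $N$,
\begin{equation}\label{pole}
w^N=-\frac{3t^2\,b^N}{z}+O(1).
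\end{equation}
Here $b^N\ne0$ in $N_{z_0}=\C^2/\C a$, because the cusp is ordinary.

The field $\xi$ vanishes near $x$. So the function $s\mapsto F(u_s,x)$ has
first derivative $0$ and second derivative $\ell(w^N(x))$ at $s=0$. Put
$\chi_\varepsilon(z)=\chi(z/\varepsilon)$, and apply (\ref{rep}) to
$(1-\chi_\varepsilon)w^N$:
\[
\ell(w^N(x))=-\Re\int_\Sigma\psi\wedge\dbar\chi_\varepsilon\,w^N .
\]
As $\varepsilon\to0$, the bounded term in (\ref{pole}) contributes
$O(\varepsilon)$. Write $\psi=\psi_0\,dz$ and use
$\int z^{-1}dz\wedge\dbar\chi_\varepsilon=2\pi i$. We obtain
\[
\frac{d^2}{ds^2}F(u_s,x)\Big|_{s=0}
=\Re\bigl(6\pi i\,t^2\,\psi_0(z_0)\,b^N\bigr).
\]
The coefficient of $t^2$ is not zero, so the right side is positive for a
suitable $t$. This contradicts extremality.
\end{proof}

\subsection{Proof of Theorem \ref{key}}

If $Y$ is compact, then $\pi$ is a covering of the simply connected manifold
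$\PP$, and hence a diffeomorphism. Suppose that $Y$ is not compact. Choose
$J$ which satisfies both Corollary \ref{start} and Proposition
\ref{generic}. Since $C\cdot C>0$, some simple $J$-holomorphic curve has
positive intersection number with $C$. Let $d$ be the least degree of such a
curve, and let $g$ be the genus of one curve of this degree. Let
$\mathcal F$ be the set of simple curves $u$ of degree $d$ and genus at most
$g$ with $[u]\cdot C>0$. They all meet $C$, so they lie in a compact subset
of $Y$.

Take $u_n\in\mathcal F$ such that $\max\rho\circ u_n$ tends to the supremum
over $\mathcal F$. By Gromov compactness, a subsequence converges to a nodal
curve. Each nonconstant component of the limit covers a simple curve of
genus at most $g$. At least one of these simple curves, say $u$, has
positive intersection number with $C$, so its degree is at least $d$. All
degrees are positive, and with multiplicities they add up to $d$. Hence $u$
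is the only nonconstant component, and $u\in\mathcal F$.

It follows that the supremum is attained at a point $u(x)$. All curves near
$u$ in its moduli space belong to $\mathcal F$, so $(u,x)$ is extremal.
Since $u$ meets $W$, this contradicts Propositions \ref{generic} and
\ref{saddle}. \qed

\subsection{Proof of Theorem \ref{Zariski}}

By Lemma \ref{integrable} we may assume that $J$ is integrable near $B$. We
use the notation of Section 4.2 and put $G=\pi_1(\PP\setminus B)$. Fix $i$,
and let $Y^*$ be the covering which corresponds to the image of
$\pi_1(U_i^*)$ in $G$. The map $\tau_i|_{U_i^*}$ lifts to $Y^*$. Since
$\tau_i$ is a local diffeomorphism, the lift determines a germ of a section
at every point of $U_i$. So it extends to a map $U_i\to Y$. The image of
$\tilde B_i$ is an irreducible closed curve in $Y$.

By Proposition \ref{confine2} and Theorem \ref{key}, the map $\pi$ is a
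diffeomorphism. Hence $\pi_1(U_i^*)\to G$ is onto, and the image of $\mu_i$
is central in $G$. This holds for every $i$. Since $\PP$ is simply
connected, $G$ is generated by the conjugates of the meridians $\mu_i$.
Therefore $G$ is abelian. By duality,
$G=H_1(\PP\setminus B)=\Z^r/\Z(d_1,\dots,d_r)$. \qed

\subsection{Proof of Theorem \ref{Stein} and Corollary \ref{Weinstein}}

Suppose that (i) fails. By Lemma \ref{duality}, there is a local maximum set
$K$ disjoint from $C$. Apply Proposition \ref{confine1} to an irreducible
component of $C$. Theorem \ref{key} then says that a component of
$\PP\setminus K$ equals $\PP$, which is absurd.

For (ii), note that $C\cdot C_i>0$ for each component $C_i$, so Lemma
\ref{positive} applies. Subtract a large constant from $-\log\|s\|^2$ and
extend it by negative values. We obtain a smooth exhaustion function
$\varphi_0$ on $\PP\setminus C$ which is strictly plurisubharmonic and has
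no critical points on $\{\varphi_0\ge0\}$. By (i), there is a smooth
function $\varphi_1$ with support in $\{\varphi_0<3\}$ which is strictly
plurisubharmonic near $\{\varphi_0\le2\}$. Let $\chi$ be smooth and convex,
with $\chi=0$ on $(-\infty,1]$ and $\chi'=1$ on $[2,\infty)$. For small
$\varepsilon>0$, the function
\[
\varphi=\chi\circ\varphi_0+\varepsilon\varphi_1
\]
is a strictly plurisubharmonic exhaustion. A small perturbation with compact
support makes it a Morse function with finitely many critical points. The
form $\omega'=-d(d\varphi\circ J)$ tames $J$ on $\PP\setminus C$. Near $C$
it is a positive multiple of the curvature form of $\cO(C)$. So it extends
to a closed form on $\PP$ taming $J$. This proves (ii).

For the corollary, we may assume by Lemma \ref{integrable} that $J$ is
integrable near $C$. At a critical point of $\varphi$, a subspace on which
the Hessian is negative definite contains no complex line. Hence all indices
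are at most 2, which gives the handle decomposition. The Liouville field
$X$, defined by $\iota_X\omega'=-d\varphi\circ J$, satisfies
$d\varphi(X)=\omega'(X,JX)$. So it is gradient-like for $\varphi$.

Finally, let $C$ be smooth. Rescale $\varphi$ so that $[\omega']=[\omega]$.
The forms $\omega_t=(1-t)\omega+t\omega'$ tame $J$. By Moser's theorem there
is an isotopy $h_t$ with $h_t^*\omega_t=\omega$. The surfaces $h_t^{-1}(C)$
are $\omega$-symplectic, and an isotopy of closed symplectic submanifolds is
induced by an ambient symplectic isotopy \cite{Au}. Thus
$(\PP\setminus C,\omega)$ is symplectomorphic to $(\PP\setminus C,\omega')$,
and the corollary follows. \qed

\end{document}
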